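\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\vir}{\mathrm{vir}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\age}{age}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{Intersection theory on KSBA moduli of elliptic surfaces}
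\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all intersection numbers of kappa classes on the KSBA compactifications of the moduli of elliptic surfaces over $\bP^1$ with a section and marked fibers, for every height and all weights. They are obtained from the Gromov--Witten potential of $\bP(4,6)$ by a translation of the variables. The same translation computes the virtual intersection numbers over a base of any genus. The main step is an integral formula for the kappa classes which holds on both sides of every wall. As applications, we treat an infinite sequence of components of the moduli of stable surfaces without boundary, and find the leading term of the kappa classes for elliptic surfaces without a section.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A family $\pi\colon(\cX,D)\to Z$ of KSBA-stable surface pairs has kappa classes
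\[
\kappa_r=\pi_*(K_{\cX/Z}+D)^{r+2},
\]
the first of which is the CM class. For curves, the intersection numbers of the analogous classes are governed by the Witten--Kontsevich theorem. Donaldson \cite{Don20} asked whether this enumerative geometry extends to stable surfaces. Alexeev \cite{Ale23,Ale26} developed the theory of these classes and computed them for products of curves and for Campedelli and certain Burniat surfaces; see also \cite{Jia22,Jia26}. Such computations start from an explicit description of one moduli space and its universal family.

Elliptic surfaces give infinitely many KSBA moduli spaces, of unbounded dimension. Their boundaries are described in \cite{LaN02,AB21,Inc20,BFH24}, and recently by Inchiostro and Zhao \cite{IZ25}, who also treat surfaces with a bisection. These descriptions change with the weights. In particular, as the weight of the section grows, the universal family undergoes La Nave flips and acquires components which are no longer fibered. In this paper we compute the kappa classes and their intersection numbers in all chambers at once.

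\subsection*{Kappa classes of elliptic surfaces}
We consider pairs
\[
(X,\ sS+a_1F_1+\cdots+a_nF_n),\qquad s,a_i\in(0,1]\cap\bQ,
\]
where $X$ is a Weierstrass fibration of height $d=\chi(\cO_X)\ge1$ over a curve of genus $g$, $S$ is its section, and the $F_i$ are fibers. Set $w_s=(1-s)d+\sum a_i$. We call these data \emph{admissible} if
\[
2g-2+w_s\ge0\qquad\text{and}\qquad(g,w_s)\ne(1,0).
\]
The first condition says that the log canonical divisor is nef, and it is then big. The second excludes only the case $g=1$, $n=0$, $s=1$.

Let $\cK$ be the stack of twisted stable maps of genus $g$ and degree $d$ to $\overline{\mathcal M}_{1,1}=\bP(4,6)$, with $n$ untwisted markings $p_i$. Let $p\colon C\to\cK$ be the coarse universal curve, $\omega$ its relative canonical class, and $\lambda$ the Hodge class on $C$.

A \emph{type} is a pair $\beta=(\delta,I)$ with $\delta\in\frac1{12}\bZ_{\ge0}$ and $I\subseteq\{1,\dots,n\}$. For $0\le u\le s$ we put
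\[
w_u(\beta)=(1-u)\delta+\sum_{i\in I}a_i,\qquad c_u(\beta)=\max\{0,\,1-w_u(\beta)\}.
\]
Let $T_\beta$ be the divisor class on $C$ swept out by the rational tails of degree $\delta$ carrying the markings $I$, and set
\begin{equation}\label{eq:Theta}
\Theta_u=\omega+\sum_i a_ip_i+(1-u)\lambda-\sum_\beta c_u(\beta)\,T_\beta .
\end{equation}

\begin{theorem}\label{thm:A}
Fix admissible data. Let $Z\to\cK$ be a morphism from a smooth projective variety whose generic point parametrizes a smooth curve. Let $(\cX,D)\to Z$ be a KSBA-stable family extending the log canonical model of the corresponding elliptic surface pair. Then
\begin{equation}\label{eq:kappa}
\kappa_r=(r+2)\int_0^s p_*\bigl(\Theta_u^{\,r+1}\bigr)\,du\qquad\text{in }H^{2r}(Z,\bQ).
\end{equation}
\end{theorem}

The stable family always exists after an alteration of $Z$, since the KSBA moduli stack is proper \cite{Kol23}. The right side of \eqref{eq:kappa} makes sense on all of $\cK$, and we denote it by $\kappa_r$ there too. Define
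\[
\langle\kappa_{r_1}\cdots\kappa_{r_k}\rangle_{g,d}=\int_{[\cK]^{\vir}}\kappa_{r_1}\cdots\kappa_{r_k}.
\]
For $g=0$ the virtual class is the fundamental class, so these are ordinary KSBA intersection numbers; see \S\ref{sec:genus0}.

\subsection*{Intersection numbers}
Let $H$ be the ten-dimensional orbifold cohomology of $\bP(4,6)$, and let $h=c_1(\cO(1))$, so that $h^2=0$. We use formal variables $q^{1/12}$, $\tau_1,\tau_2,\dots$, and $y_1,\dots,y_n$ with $y_i^2=0$. Put $Q^\beta=q^\delta\prod_{i\in I}y_i$. For a series $G$, write $G_\beta$ for the coefficient of $Q^\beta$, and $[G]_+$ for the part with nonnegative powers of $z$.

For a series $\mu(z)$ with coefficients in $H[z]$ and no constant term in the formal variables, the descendant potentials and the $J$-function of $\bP(4,6)$ are
\begin{align*}
\mathcal F_g(\mu)&=\sum_{\delta,j}\frac{q^\delta}{j!}\bigl\langle\mu(-\psi),\dots,\mu(-\psi)\bigr\rangle_{g,j,\delta},\\
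\cJ(\mu)&=z+\mu(z)+\sum_{\delta,j}\frac{q^\delta}{j!}\,\ev_{1*}\Bigl(\frac{\prod_{i=2}^{j+1}\mu(-\psi_i)}{z-\psi_1}\Bigr).
\end{align*}
The push-forwards are taken against the genus zero virtual classes. Finally, set
\[
f(x)=\sum_{r\ge1}(r+2)\tau_rx^{r+1},\qquad
V_\beta(z)=\frac1z\int_0^s f\bigl((1-u)h-c_u(\beta)z\bigr)\,du .
\]
Since $h^2=0$, no negative power of $z$ occurs in $V_\beta$.

\begin{theorem}\label{thm:B}
Fix the weights $s,a_1,\dots,a_n$. The following statements hold.
\begin{enumerate}
\item There is a unique series $\mu$ such that
\begin{equation}\label{eq:RH}
\Bigl[\sum_\beta Q^\beta e^{-V_\beta(z)}\cJ(\mu)_\beta\Bigr]_+=z+y_1+\cdots+y_n .
\end{equation}
\item For every $g$ and $d$ for which the data are admissible,
\[
\Bigl\langle\exp\sum_{r\ge1}\tau_r\kappa_r\Bigr\rangle_{g,d}
=\text{the coefficient of }q^dy_1\cdots y_n\text{ in }\mathcal F_g(\mu).
\]
\end{enumerate}
\end{theorem}

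Equation \eqref{eq:RH} is an explicit recursion involving only genus zero invariants; see \eqref{eq:rec}. The potentials $\mathcal F_g$ are known, and are governed by a bigraded Toda hierarchy (Remark \ref{rem:toda}). In this sense Theorem \ref{thm:B} is a Witten--Kontsevich theorem for elliptic surfaces. For $0<s\ll1$, the range studied in \cite[\S5]{IZ25}, we solve \eqref{eq:RH} in closed form. The terms of the solution correspond to Kodaira's additive fibers and to the simple elliptic singularity (Corollary \ref{cor:small} and Example \ref{ex:table}).

\subsection*{Stable surfaces and surfaces without a section}
Take $g=n=0$, $d\ge3$ and $s=(d-2)/d$. The log canonical model contracts $S$, so it is a stable surface with no boundary. By \cite{BFH24}, for $d\ne4$ these surfaces are dense in an irreducible component of the moduli stack of stable surfaces. Its normalization $\overline{\mathcal P}_d$ has dimension $10d-2$ and is birational to $\cK$.

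\begin{corollary}\label{cor:KSB}
For $d\ge3$, $d\neq4$, the integral $\int_{\overline{\mathcal P}_d}\exp\sum\tau_r\kappa_r$ is the coefficient of $q^d$ in $\mathcal F_0(\mu)$, where $\mu$ solves \eqref{eq:RH} for $n=0$ and $s=(d-2)/d$.
\end{corollary}

For surfaces without a section, of any index and possibly with multiple fibers, Proposition \ref{prop:torsor} reduces the leading term of the kappa classes to Theorem \ref{thm:B}.

We note two limitations. Without a section we obtain only this leading term. For $g>0$, the stack $\cK$ has components along which the base curve is always singular, and our numbers are virtual in the sense of Gromov--Witten theory. We do not isolate the contribution of the main component, nor compare $[\cK]^{\vir}$ with the virtual class of \cite{Jia22}.

\subsection*{Relation to earlier work}
For curves, the passage from kappa classes to descendants by a translation goes back to Manin and Zograf \cite{MZ00}, and weighted points are treated in \cite{AG08,BC22}. Twisting a line bundle along rational tails, and translating by a truncated $I$-function, are ideas from quasimap theory \cite{CK17,Zho22}. Section \ref{sec:numbers} follows this pattern, although it uses no quasimap wall-crossing theorem. Formula \eqref{eq:kappa} resembles the volume formula for torus actions of complexity one \cite{PS11}, with the order of pole along $S$ in place of a torus weight. The new point is that the kappa classes of a single KSBA moduli space are averages over an interval of quasimap stability conditions. This accounts for all the flips without performing any of them.

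\subsection*{Outline of the paper}
Section \ref{sec:prelim} collects what we need about twisted stable maps. Theorem \ref{thm:A} is proved in Section \ref{sec:kappa}, and Theorem \ref{thm:B} in Section \ref{sec:numbers}. Section \ref{sec:torsor} treats surfaces without a section.

\begin{itemize}
\item We work over $\mathbb C$, with rational coefficients.
\item The degree of a map to $\bP(4,6)$ is the degree of the pullback $L$ of $\cO(1)$. Thus $12\lambda$ is the pullback of the class of a point under the $j$-map.
\item For orbifold Gromov--Witten theory we follow \cite[\S\S1--2]{CCLT09}. The $\psi$ classes are those of the coarse curves, and $\ev_*$ includes the involution of the inertia stack. We suppress $\ev_i^*$ in insertions such as $\mu(-\psi_i)$.
\end{itemize}

\section{Twisted stable maps to $\bP(4,6)$}\label{sec:prelim}

\subsection{Light tails}
For $\beta=(\delta,I)$, let $\cK_{g,k}(\beta)$ be the stack of twisted stable maps \cite{AV02} of genus $g$ and degree $\delta$, with untwisted markings $p_i$ for $i\in I$ and with $k$ \emph{auxiliary} markings. The auxiliary markings may be twisted, and they enter \eqref{eq:Theta} with weight one. Thus $\cK=\cK_{g,0}(d,\{1,\dots,n\})$.

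\begin{defn}
The triple $(g,k,\beta)$ is \emph{allowed} if
\begin{enumerate}
\item $\delta>0$ or $2g-2+k+|I|>0$; and
\item $w_s(\beta)\ge2$ in case $g=k=0$.
\end{enumerate}
A \emph{tail} is a connected subcurve of genus zero which meets the rest of the curve in exactly one point and contains no auxiliary marking. It is \emph{light} if its type $\gamma$ satisfies $w_s(\gamma)<1$.
\end{defn}

Admissible data give an allowed triple. By stability, a tail has positive degree or at least two markings; we call such types \emph{tail types}. The only other types are $0=(0,\emptyset)$ and $\{i\}=(0,\{i\})$.

\begin{lemma}\label{lem:nested}
For an allowed triple, two light tails are disjoint or nested. Distinct light tails of the same type are disjoint.
\end{lemma}

\begin{proof}
Two tails which are neither disjoint nor nested cover the curve. If both are light, this gives $g=k=0$ and $w_s(\beta)<2$. If two distinct nested tails had the same type, their difference would be an unmarked rational subcurve of degree zero attached at two points, contradicting stability.
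\end{proof}

Let $\mathfrak P$ be the smooth Artin stack of pointed nodal curves, with the same discrete data, endowed with a line bundle which has nonnegative degree on each component and positive degree on each unstable component. The $j$-map defines a morphism $\cK_{g,k}(\beta)\to\mathfrak P$. For a light tail type $\gamma$, let
\[
\iota_\gamma\colon\mathfrak D_\gamma\longrightarrow\mathfrak P
\]
parametrize curves with a chosen tail of type $\gamma$. It is the normalization of a normal crossing divisor. Its normal bundle has class $-\psi-\psi'$, where $\psi'$ is the cotangent class at the node on the tail and $\psi$ is the one on the other branch. By Lemma \ref{lem:nested}, the universal tail over $\mathfrak D_\gamma$ embeds in the universal curve over $\mathfrak P$ as a Cartier divisor $T_\gamma$. The classes in \eqref{eq:Theta} are pulled back from here.

\subsection{Gromov--Witten theory}
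We use the following standard properties \cite{AGV08}. The virtual class pulls back under forgetting an untwisted marking. Its pullback along $\iota_\gamma$ is the product of the virtual classes of the two sides, glued by the orbifold Poincar\'e pairing. We also use the formula of Coates, Corti, Lee and Tseng \cite{CCLT09}: for $\delta>0$, on $\cK_{0,1}(\delta,\emptyset)$ one has
\begin{equation}\label{eq:CCLT}
\ev_*\frac1{z-\psi}=z\,\mathbf I_\delta,\qquad
\mathbf I_\delta=\frac{\mathbf 1_{\langle\delta\rangle}}{\prod_{w\in\{4,6\}}\ \prod_{0<b\le w\delta,\ b-w\delta\in\bZ}(wh+bz)} .
\end{equation}
Here $\mathbf 1_{\langle\delta\rangle}$ is the unit of the sector indexed by the fractional part of $\delta$. It is zero if $\delta\notin\frac14\bZ\cup\frac16\bZ$. We put $\mathbf I_0=1$.

\subsection{Genus zero}\label{sec:genus0}
For $n=0$, the irreducibility in the next lemma appears in \cite{BFH24}.

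\begin{lemma}\label{lem:genus0}
If $g=0$ and $d\ge1$, then $\cK$ is irreducible and $[\cK]^{\vir}=[\cK]$.
\end{lemma}

\begin{proof}
A nonconstant map from a smooth pointed twisted curve to $\bP(4,6)$ is unobstructed, since its differential has torsion cokernel. So the locus in $\cK$ of smooth curves is smooth of the virtual dimension $v=10d-2+n$. It is irreducible, being dominated by an open set of Weierstrass coefficients and markings. Every component of $\cK$ has dimension at least $v$, so it suffices to show that the strata of singular curves have dimension less than $v$.

Divide a singular curve into pieces: its components of positive degree, and its maximal connected contracted subcurves. A piece of degree $\delta$ with $l$ special points has virtual dimension $10\delta-2+l-\sum\age$. It moves in at most this dimension, unless it is contracted and constrained to lie over $j=0$ or $1728$. In that case it moves in dimension at most $l-3$, an excess of at most $\sum\age-1$.

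Each node of age zero between two pieces imposes one condition, because on a piece of positive degree the corresponding point moves freely. If there are $e\ge1$ nodes between pieces, the stratum therefore has dimension at most $v-e$ plus the sum of the excesses. Each such node lies on at most one contracted piece, all ages are less than one, and the markings have age zero. So the sum of the excesses is less than $e$.
\end{proof}

If moreover $w_s>2$, the section is not contracted. The fibration is then determined by the stable pair, through $F_1$ if $n>0$ and through $K_X$ if $n=0$. Hence $\cK$ is birational to the closure of the locus of these pairs in the KSBA moduli stack. By Theorem \ref{thm:A}, the numbers $\langle\kappa_{r_1}\cdots\kappa_{r_k}\rangle_{0,d}$ are the integrals over that closure. In the same way, Corollary \ref{cor:KSB} follows from Theorems \ref{thm:A} and \ref{thm:B}.

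\section{Kappa classes of Weierstrass fibrations}\label{sec:kappa}

In this section we prove Theorem \ref{thm:A}. We split the direct images of the log pluricanonical sheaves into bundles coming from the base curve, and then apply Riemann--Roch. We keep the notation of the theorem, and write $\cC\to Z$ for the family of twisted curves and $\rho\colon\cC\to C$ for its coarse space. We use $p$ for both projections to $Z$.

\subsection{Line bundles on the base curve}
Fix $u\in[0,s]$ and a fiber of $p$. Call a tail \emph{$u$-light} if $w_u<1$ on it. Subtails of a $u$-light tail are $u$-light. For a component $G$ lying in no $u$-light tail, let $G^+$ be the union of $G$ with the $u$-light tails attached to it.

\begin{lemma}\label{lem:nef}
The class $\Theta_u$ has degree zero on each component of a $u$-light tail. On any other component $G$, its degree is
\[
\theta_G=\deg\omega|_{G^+}+w_u(G^+)\ \ge\ 0 .
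\]
\end{lemma}

\begin{proof}
The local branch of $T_\gamma$ corresponding to a tail $T$ has degree $-1$ on the component of $T$ through the attaching node. It has degree $1$ on the other component through that node, and degree $0$ elsewhere. Since $\deg\omega|_T=-1$, the degree of $\Theta_u$ on a $u$-light tail $T$ is $-1+w_u(T)+c_u(T)=0$. Applying this to all subtails gives the first claim. The formula for $\theta_G$ follows in the same way.

The degree of $\omega|_{G^+}$ is negative only if $G^+$ is a tail or is the whole curve and $g=0$. In the first case $w_u(G^+)\ge1$, and in the second $w_u(G^+)\ge w_s\ge2$.
\end{proof}

Let $\gamma=(\delta,I)$ be a light tail type. By representability, the stabilizer at the node of a tail of type $\gamma$ has order $r_\gamma$ equal to the denominator of $\delta$. So $\rho^*T_\gamma=r_\gamma\cT_\gamma$ for an effective Cartier divisor $\cT_\gamma$ on $\cC$. Choose $m\ge2$ such that $ms$ and all $ma_i$ are integers. For an integer $0\le k\le ms$, define
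\[
\cN_{m,k}=\omega_{\cC/Z}^{\otimes m}\otimes L^{\otimes(m-k)}\Bigl(\sum_i ma_ip_i-\sum_\gamma m\,c_{k/m}(\gamma)\,r_\gamma\cT_\gamma\Bigr).
\]
All coefficients are integers, and $c_1(\cN_{m,k})=m\,\rho^*\Theta_{k/m}$.

\begin{lemma}\label{lem:vanishing}
One has $R^1p_*\cN_{m,k}=0$, and $p_*\cN_{m,k}$ is locally free.
\end{lemma}

\begin{proof}
It suffices to prove that $H^1$ vanishes on each fiber. Put $u=k/m$ and $\cN=\cN_{m,k}$. On a $u$-light tail, $\cN$ has degree zero on every component. By induction starting from the leaves, all stabilizers act trivially on $\cN$, including the one at the attaching node. So $\cN$ is trivial on the tail.

We may therefore delete these tails, together with the stack structure at the attaching points, without changing $H^1$. On the remaining connected twisted curve $\cC'$, Lemma \ref{lem:nef} gives
\[
\deg\,(\cN\otimes\omega_{\cC'}^{-1})|_G=(m-1)\theta_G+w_u(G^+)\ge0
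\]
for each component $G$. The total degree is $(m-1)(2g-2+w_u)+w_u$, which is positive by admissibility. Serre duality gives $H^1(\cC',\cN)=0$.
\end{proof}

\subsection{Log pluricanonical sheaves}

\begin{prop}\label{prop:split}
For $m$ sufficiently large and divisible,
\[
\pi_*\cO_{\cX}\bigl(m(K_{\cX/Z}+D)\bigr)\ \simeq\bigoplus_{0\le k\le ms,\ k\ne1}p_*\cN_{m,k}.
\]
\end{prop}

\begin{proof}
Let $\varphi\colon\cY\to\cC$ be the pullback of the universal curve over $\overline{\mathcal M}_{1,1}$, and put $D_{\cY}=sS+\sum a_iF_i$. We have $\omega_{\cY/\cC}=\varphi^*L$. The monomials $x^i$ and $x^iy$ in the Weierstrass coordinates give
\[
\varphi_*\cO_{\cY}(msS)=\bigoplus_{0\le k\le ms,\ k\ne1}L^{-k}.
\]
Hence
\begin{equation}\label{eq:split}
\varphi_*\cO_{\cY}\bigl(m(K_{\cY/Z}+D_{\cY})\bigr)=\bigoplus_k\cN_{m,k}(E_k),\qquad E_k=\sum_\gamma m\,c_{k/m}(\gamma)\,\rho^*T_\gamma .
\end{equation}
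This identifies the generic fibers of the two sheaves in the statement. Both are locally free on the smooth variety $Z$. It therefore suffices to show that they agree over the local ring $A$ of each point of codimension one.

The pair $(\cY_A,D_{\cY})$ is locally stable over $A$, since it is a family of pointed nodal curves over a family of pointed nodal curves; see \cite{AV00,AB21}. Its coarse space map is an isomorphism in codimension one. So $(\cX_A,D)$ is its relative log canonical model, and the two pairs have the same log pluricanonical sections.

By \eqref{eq:split}, it remains to show that every nonzero section of $\cN_{m,k}(E_k)$ on $\cC_A$ vanishes along $E_k$. Let $\Delta$ be its divisor. The support of $E_k$ is a proper subcurve of the special fiber, so its intersection form is negative definite. By Lemma \ref{lem:nef}, $\Delta-E_k$ has degree zero on each of its components. Write $\Delta-E_k=P-N$, with $P,N$ effective and without common components. Then $N$ is supported on $E_k$, and $N^2=P\cdot N\ge0$. Hence $N=0$.
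\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}
We use the Riemann--Roch theorem for singular varieties \cite[Theorem 18.3]{Ful98}. For $m$ large and divisible, the higher direct images of $m(K_{\cX/Z}+D)$ vanish, and
\[
\ch_r\pi_*\cO_{\cX}\bigl(m(K_{\cX/Z}+D)\bigr)=\frac{m^{r+2}}{(r+2)!}\,\kappa_r+O(m^{r+1}).
\]

Write $\cN_{m,k}=\rho^*N\otimes\mathcal B$, where $N$ is a line bundle on $C$ and $\mathcal B$ is one of the finitely many bundles $L^i(\sum j_\gamma\cT_\gamma)$ with $0\le i,j_\gamma<12$. Then $c_1(N)=m\Theta_{k/m}+O(1)$, and $\rho_*\mathcal B$ has rank one on the integral variety $C$. Riemann--Roch for $N\otimes\rho_*\mathcal B$, together with Lemma \ref{lem:vanishing}, gives
\[
\ch_r\,p_*\cN_{m,k}=\frac{m^{r+1}}{(r+1)!}\,p_*\bigl(\Theta_{k/m}^{\,r+1}\bigr)+O(m^r),
\]
uniformly in $k$. Sum over $k$, apply Proposition \ref{prop:split}, and divide by $m^{r+2}$. The resulting Riemann sums converge to \eqref{eq:kappa}. \qed

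\section{Intersection numbers of kappa classes}\label{sec:numbers}

For every allowed triple we consider on $\cK_{g,k}(\beta)$ the classes
\[
\mathsf K=\int_0^sp_*f(\Theta_u)\,du,\qquad
\mathsf K^{\log}=\int_0^sp_*f\bigl(\omega^{\log}+(1-u)\lambda\bigr)\,du .
\]
Here $\omega^{\log}$ is $\omega$ plus the sum of all the markings. On $\cK$ we have $\mathsf K=\sum\tau_r\kappa_r$.

\subsection{The contribution of the tails}
List the light tail types of degree at most that of $\beta$ as $\gamma_1,\dots,\gamma_N$. Choose the order so that a proper subtail always has an earlier type than the tail containing it.

\begin{lemma}\label{lem:boundary}
One has
\[
\mathsf K=\mathsf K^{\log}+\sum_{i\in I}V_{\{i\}}(-\psi_i)+\sum_{l=1}^N\iota_{\gamma_l*}\frac{V_{\gamma_l}(-\psi)-V_{\gamma_l}(\psi')}{-\psi-\psi'},
\]
where $h$ is evaluated at the marking or at the node.
\end{lemma}

\begin{proof}
Fix $u$ and work over $\mathfrak P$. We pass from $\omega^{\log}+(1-u)\lambda$ to $\Theta_u$ by subtracting first the divisors $(1-a_i)p_i$, and then the divisors $c_u(\gamma_l)T_{\gamma_l}$ in order. At each step, let $c$ be the coefficient and $h$ the restriction of $\lambda$ to the marking or node. Put
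\[
\phi(x)=f\bigl((1-u)h-cx\bigr),\qquad v(x)=\frac{\phi(x)-\phi(0)}x .
\]
After pullback to $\cK_{g,k}(\beta)$ we have $\phi(0)=0$, and the integral of $v$ over $u$ is the corresponding $V$.

For a marking, $\omega^{\log}|_{p_i}=0$ and $p_i|_{p_i}=-\psi_i$. So the push-forward of $f$ changes by $v(-\psi_i)$.

For a tail type $\gamma$ with $c>0$, let $\Theta'$ be the class before the step and $T=T_\gamma$. Let $\sigma\subset T$ be the section of $T\to\mathfrak D_\gamma$ given by the node, and put $\xi=\sigma+\psi'$ and $z=-\psi$. Then $\xi(\xi-\psi')=\xi\sigma=0$. Hence the push-forward of a polynomial $G(\xi)$ to $\mathfrak D_\gamma$ is $(G(\psi')-G(0))/\psi'$. We claim that
\[
T|_T=z-\xi,\qquad\Theta'|_T=(1-u)h-c\,\xi .
\]
The first identity holds because $T$ and the complementary subcurve add up to the pullback of a branch of the boundary divisor. For the second, all proper subtails of $T$ have already been treated. As in Lemma \ref{lem:nef}, both sides then have degree $-c$ on the component containing $\sigma$ and degree zero on the others. They also agree along $\sigma$. Since the fibers have genus zero, they are equal.

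It follows that $f(\Theta'-cT)-f(\Theta')$ is the push-forward from $T$ of
\[
\frac{\phi(z)-\phi(\xi)}{z-\xi}.
\]
Its image on $\mathfrak D_\gamma$ is the second divided difference of $\phi$ at $z,\psi',0$, which is $(v(z)-v(\psi'))/(z-\psi')$. Now integrate over $u$.
\end{proof}

\begin{example}[The CM class]
The same computation for $r=1$ gives
\[
\kappa_1=3\int_0^sp_*\Bigl(\omega+\sum a_ip_i+(1-u)\lambda\Bigr)^2du+\sum_\gamma\Bigl(3\int_0^sc_u(\gamma)^2du\Bigr)\iota_{\gamma*}1 .
\]
If $\gamma$ has degree $\delta>0$, its coefficient is $(c_s(\gamma)^3-c_0(\gamma)^3)/\delta$. When $w_s(\gamma)<1<w_0(\gamma)$ this is $(1-w_s(\gamma))^3/\delta$, the contribution of the La Nave flip of the section over the tail.
\end{example}

\subsection{The translation}
We first define $\mu$ geometrically, and verify \eqref{eq:RH} afterwards. Put
\[
\mu_0=z\,(e^{V_0(z)}-1),\qquad\mu_{\{i\}}=e^{V_{\{i\}}(z)}.
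\]
For a tail type $\gamma$, define by push-forward from $\cK_{0,1}(\gamma)$
\begin{equation}\label{eq:mu}
J_\gamma=\ev_*\frac{e^{\mathsf K}}{z-\psi},\qquad
P_\gamma=\ev_*\frac{e^{\mathsf K-V_\gamma(\psi)}}{z-\psi},\qquad
\mu_\gamma=e^{V_\gamma(z)}P_\gamma-J_\gamma .
\end{equation}
Equivalently,
\begin{equation}\label{eq:mu2}
\mu_\gamma=\ev_*\Bigl(e^{\mathsf K}\,\frac{e^{V_\gamma(z)-V_\gamma(\psi)}-1}{z-\psi}\Bigr).
\end{equation}
So $\mu_\gamma$ has no negative powers of $z$, and it vanishes unless $\gamma$ is light. Set $\mu=\sum_\beta Q^\beta\mu_\beta$.

\begin{theorem}\label{thm:desc}
Let $(g,k,\beta)$ be allowed, and let $t_1,\dots,t_k\in H[z]$. Then
\[
\int_{[\cK_{g,k}(\beta)]^{\vir}}e^{\mathsf K}\prod_{i=1}^kt_i(\psi_i)
\]
is the coefficient of $Q^\beta$ in
\[
\sum_{\delta,j}\frac{q^\delta}{j!}\bigl\langle t_1(\psi),\dots,t_k(\psi),\mu(-\psi),\dots,\mu(-\psi)\bigr\rangle_{g,k+j,\delta}.
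\]
\end{theorem}

\begin{proof}
We remove the three kinds of terms in Lemma \ref{lem:boundary} in turn. Throughout, $\alpha$ denotes the product of the insertions at the existing auxiliary markings, and all integrals are virtual.

\smallskip\noindent\emph{Step 1: tails.}
Let $\mathsf K^{(l)}$ be obtained by keeping only the first $l$ boundary terms in Lemma \ref{lem:boundary}, and put $\gamma=\gamma_l$. Let $\iota^{(j)}$ be the map from the stack of curves with $j$ distinct ordered tails of type $\gamma$. For a polynomial $b$ in the classes at the node, the self-intersection formula for a normal crossing divisor gives
\[
\exp(\iota_{\gamma*}b)=\sum_{j\ge0}\frac1{j!}\,\iota^{(j)}_*\prod_{i=1}^j\frac{e^{(-\psi_i-\psi_i')b_i}-1}{-\psi_i-\psi'_i}.
\]

The chosen tails are disjoint. Cutting them off leaves a point of $\cK_{g,k+j}(\beta-j\gamma)$, whose triple is again allowed, and $j$ points of $\cK_{0,1}(\gamma)$. The class $\mathsf K^{(l-1)}$ restricts to the sum of the corresponding classes on these factors. This is clear for $\mathsf K^{\log}$ and for the terms at the markings. For the boundary terms it follows from Lemma \ref{lem:nested}: a tail of earlier type is either disjoint from all the chosen tails, or properly contained in one of them.

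On $\cK_{0,1}(\gamma)$ every tail has a type earlier than $\gamma$, so $\mathsf K^{(l-1)}=\mathsf K$ there. The splitting property and \eqref{eq:mu2} now give
\[
\int_{\cK_{g,k}(\beta)}e^{\mathsf K^{(l)}}\alpha
=\sum_{j\ge0}\frac1{j!}\int_{\cK_{g,k+j}(\beta-j\gamma)}e^{\mathsf K^{(l-1)}}\alpha\prod_{i=k+1}^{k+j}\mu_\gamma(-\psi_i).
\]
Apply this for $l=N,\dots,1$. The boundary terms are replaced by any number of insertions of $\sum_\gamma Q^\gamma\mu_\gamma(-\psi)$, the sum running over the tail types.

\smallskip\noindent\emph{Step 2: markings.}
Each remaining marking $p_i$ carries the factor $e^{V_{\{i\}}(-\psi_i)}$. Since $y_i^2=0$, this is the same as allowing any number of insertions of $\sum_iy_i\mu_{\{i\}}(-\psi)$. We now regard all markings as auxiliary.

\smallskip\noindent\emph{Step 3: the class $\mathsf K^{\log}$.}
Let $\varpi$ forget an additional untwisted marking with cotangent class $\psi_\bullet$. Identifying $\varpi$ with the universal curve, we get
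\[
\mathsf K^{\log}=\varpi_*\bigl(-\psi_\bullet V_0(-\psi_\bullet)\bigr),\qquad
\varpi^*\mathsf K^{\log}=\mathsf K^{\log}+V_0(-\psi_\bullet).
\]
The second identity is the computation in Lemma \ref{lem:boundary} for a marking of weight zero. Also $\psi_\bullet(\psi_i-\varpi^*\psi_i)=0$ for every other marking. So, for a parameter $\theta$, multiplying an integrand $e^{\theta\mathsf K^{\log}}\alpha$ by $\mathsf K^{\log}$ has the same effect as adding one insertion of $zV_0e^{\theta V_0}$ at $z=-\psi$.

Put $\nu_\theta=z(e^{V_0}-e^{\theta V_0})$. It follows that
\[
\sum_{j\ge0}\frac1{j!}\int e^{\theta\mathsf K^{\log}}\alpha\prod_{i=1}^j\nu_\theta(-\psi_{\bullet_i}),
\]
where the $j$-th term has $j$ additional markings, has zero derivative in $\theta$. Since $\nu_1=0$ and $\nu_0=\mu_0$, the factor $e^{\mathsf K^{\log}}$ may be replaced by any number of insertions of $\mu_0(-\psi)$.
\end{proof}

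\subsection{Proof of Theorem \ref{thm:B}}
For the series $\mu$ just constructed, part (2) is the case $k=0$ of Theorem \ref{thm:desc}.

The case $(g,k)=(0,1)$ shows that, for every tail type $\gamma$,
\[
\cJ(\mu)_\gamma=\mu_\gamma+J_\gamma=e^{V_\gamma}P_\gamma .
\]
The series $P_\gamma$ has only negative powers of $z$, so $[e^{-V_\gamma}\cJ(\mu)_\gamma]_+=0$.

For the types $0$ and $\{i\}$, the push-forwards in the definition of $\cJ(\mu)$ do not contribute. Indeed, they involve maps of degree zero, so their $\psi$ classes come from $\overline{M}_{0,j+1}$, of dimension $j-2$. But at least $j-1$ insertions equal $\mu_0(-\psi)$, which is divisible by $\psi$. Thus $\cJ(\mu)_0=ze^{V_0}$ and $\cJ(\mu)_{\{i\}}=e^{V_{\{i\}}}$. This proves \eqref{eq:RH}.

For uniqueness, write $\cJ^-(\mu)=\cJ(\mu)-z-\mu$. Equation \eqref{eq:RH} is equivalent to
\begin{equation}\label{eq:rec}
(z+\mu)_\beta=e^{V_\beta}\Bigl(\bigl(z+\textstyle\sum_iy_i\bigr)_\beta+\bigl[(1-e^{-V_\beta})\,\cJ^-(\mu)_\beta\bigr]_+\Bigr)\qquad\text{for all }\beta .
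\end{equation}
The factor $1-e^{-V_\beta}$ lies in the ideal generated by the $\tau_r$. So \eqref{eq:rec} determines $\mu$ order by order in these variables. \qed

\subsection{Applications of Theorem \ref{thm:B}}

\begin{corollary}\label{cor:small}
Fix $a_1,\dots,a_n$. For $0<s\ll1$, the solution of \eqref{eq:RH} is
\[
\mu(z)=-z+\Bigl[\sum_{\substack{\beta=(\delta,I)\\ w_0(\beta)\le1}}Q^\beta\,z^{1-|I|}\,e^{V_\beta(z)}\,\mathbf I_\delta\Bigr]_+ .
\]
\end{corollary}

\begin{proof}
For $s$ small, every light tail type $\gamma=(\delta,I)$ has $w_0(\gamma)\le1$. On the universal curve over $\cK_{0,1}(\gamma)$, all tails are then $u$-light for every $u\in[0,s]$. As in Lemma \ref{lem:boundary},
\[
\Theta_u=(1-u)h-c_u(\gamma)(\sigma+\psi),
\]
where $\sigma$ is the auxiliary marking. Hence $\mathsf K=V_\gamma(\psi)$. By \eqref{eq:CCLT} and the string equation, $P_\gamma=z^{1-|I|}\mathbf I_\delta$. Finally $\mu_\gamma=[e^{V_\gamma}P_\gamma]_+$ by \eqref{eq:mu}. Tail types which are not light contribute zero to both sides, and the types $0$ and $\{i\}$ agree by definition.
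\end{proof}

\begin{example}\label{ex:table}
For $n=0$ the sum has eight terms besides $\delta=0$. Contracting a tail of degree $\delta$ leaves a point at which the Weierstrass coefficients satisfy $\min\{\operatorname{ord}(A)/4,\operatorname{ord}(B)/6\}=\delta$. The terms thus correspond to the additive fibers and to the simple elliptic singularity $\widetilde E_8$, as follows. We omit the factors $\mathbf 1_{\langle\delta\rangle}$.
\begin{center}
\renewcommand{\arraystretch}{1.7}
\begin{tabular}{|c|c|c||c|c|c|}
\hline
$\delta$ & \textbf{Type} & $z\,\mathbf I_\delta$ & $\delta$ & \textbf{Type} & $z\,\mathbf I_\delta$\\ \hline
$1/6$ & II & $\frac3{2z}$ & $2/3$ & IV$^*$ & $\frac9{640z^6}$\\ \hline
$1/4$ & III & $\frac4{3z^2}$ & $3/4$ & III$^*$ & $\frac{16}{2835z^7}$\\ \hline
$1/3$ & IV & $\frac9{8z^3}$ & $5/6$ & II$^*$ & $\frac{27}{11200z^8}$\\ \hline
$1/2$ & I$_0^*$ & $\frac1{12z^4}\bigl(1-\frac{17h}z\bigr)$ & $1$ & $\widetilde E_8$ & $\frac1{17280z^9}\bigl(1-\frac{691h}{30z}\bigr)$\\ \hline
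\end{tabular}
\end{center}
\end{example}

\begin{remark}\label{rem:toda}
The quantum cohomology of $\bP(4,6)$ is semisimple by the presentation in \cite{CCLT09}. So the potentials $\mathcal F_g$ are given by the Givental--Teleman formula \cite{Tel12}. Moreover, the theory of the gerbe $\bP(4,6)\to\bP(2,3)$ decomposes into two copies of the theory of $\bP(2,3)$ \cite{Joh09,TT16}. The total descendant potential of the latter is a tau function of the extended bigraded Toda hierarchy \cite{MT08,CL13}. By Theorem \ref{thm:desc}, on the allowed terms, inserting kappa classes for any choice of weights only translates the arguments of these tau functions.
\end{remark}

\section{Elliptic surfaces without a section}\label{sec:torsor}

Let $Z$ be a smooth projective variety, and let $\pi\colon\cX\to Z$ be a projective locally stable family with $K_{\cX/Z}$ relatively nef. Assume that:
\begin{itemize}
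\item the generic fiber $X$ is a smooth minimal surface of Kodaira dimension one, with $\chi(\cO_X)=d\ge1$, fibered over a curve of genus $g$;
\item its multiple fibers are labelled, have smooth reductions, and have multiplicities $m_1,\dots,m_n$;
\item its Jacobian fibration $J$ has at worst nodal fibers, and the resulting point of $\cK$ extends to a morphism $Z\to\cK$.
\end{itemize}
The labelling and the extension can be arranged by an alteration of $Z$. Put $a_i=1-1/m_i$.

\begin{prop}\label{prop:torsor}
Let $R$ be a $\bQ$-Cartier divisor on $\cX$ of degree $e$ on the elliptic fibers of $X$. Then
\[
\pi_*(K_{\cX/Z}+\epsilon R)^{r+2}=e\,\epsilon\,\lim_{s\to0}\frac{\kappa_r}{s}+O(\epsilon^2),
\]
where $\kappa_r$ is the class \eqref{eq:kappa} for the weights $s,a_1,\dots,a_n$.
\end{prop}

\begin{proof}
A multisection $B$ of degree $b$ defines a dominant map $X\dashrightarrow J$, $x\mapsto bx-B$. By the canonical bundle formula, pullback identifies the log canonical ring of $(J,\sum a_iF_i)$ with the canonical ring of $X$, in sufficiently divisible degrees. Let $W$ be a smooth projective model of $\cX$ mapping to both $\cX$ and $C$. Under this identification, the difference of the pullbacks of $K_{\cX/Z}$ and $\Theta_0$ is a $\bQ$-divisor on $W$ which does not dominate $Z$. We claim that it is zero.

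This can be tested on germs of curves in $W$ whose generic points lie over a given dense open subset of $Z$. So we may replace $Z$ by the spectrum of the local ring $A$ of such a curve. A log pluricanonical form on the generic fiber extends to a locally stable model if and only if it has at most logarithmic poles along all divisorial valuations over the closed point. In characteristic zero, this condition is preserved and reflected by finite extensions of function fields. So the canonical algebra of $\cX_A$ is the log canonical algebra of $(\cY_A,\sum a_iF_i)$. By the proof of Proposition \ref{prop:split}, this is the section algebra of $\Theta_0$.

The divisor $K_{\cX_A}$ is semiample, by abundance for log canonical threefolds \cite{KMM94}. The class $\Theta_0$ is semiample as well, since by Lemma \ref{lem:nef} it is trivial on some rational tails and positive on all other components. Two semiample divisors with the same section algebra agree on a common model. This proves the claim.

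By the projection formula, $\pi_*K_{\cX/Z}^{r+2}=0$ and $\pi_*(K_{\cX/Z}^{r+1}R)=e\,p_*\Theta_0^{r+1}$. Comparing with \eqref{eq:kappa} finishes the proof.
\end{proof}

\begin{example}
Consider a family of surfaces of Kodaira dimension one with a bisection as in \cite[\S3]{IZ25}, such that $(\cX,\epsilon_1R+\epsilon_2F)\to Z$ is KSBA-stable for all $0<\epsilon_1\ll\epsilon_2\ll1$. Then $K_{\cX/Z}$ is relatively nef, $e=4$, and the kappa classes $\kappa_r(\epsilon_1,\epsilon_2)$ are polynomial in the weights. Suppose that $g=0$ and that $Z\to\cK$ is generically finite and surjective. Then
\[
\lim_{\epsilon_1\to0}\ \epsilon_1^{-k}\int_Z\prod_{i=1}^k\kappa_{r_i}(\epsilon_1,0)
=4^k\deg(Z/\cK)\,\lim_{s\to0}\ s^{-k}\langle\kappa_{r_1}\cdots\kappa_{r_k}\rangle_{0,d},
\]
and the right side is given by Theorem \ref{thm:B} and Corollary \ref{cor:small}.
\end{example}

\end{document}
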